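# Sparsity Capture in Data Streams: $\ell_2$ Heavy Hitters Need More Than $\varepsilon^{-2}$ Words

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finding the $\ell_2$ heavy hitters of an insertion-only stream is a basic task in data analysis. Over a universe of size $n$, the answer fits into $O(\varepsilon^{-2})$ words of $\log n$ bits. It has been open whether a one-pass algorithm can work within that much memory. We show that it cannot. Our argument has a parallel in random sub-channeling in massive random access, where the receiver faces only a few users at a time and detects them jointly over many time-slots. We prove three results. i) Every algorithm with small memory listens to a sparse sub-channel in each time-slot, and an outside observer can tell which one. ii) With failure probability $1/n\le\delta\le 1/3$ and $n^{-1/50}\le\varepsilon\le1/80$, every one-pass algorithm needs
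$$\Omega\Big(\varepsilon^{-2}\big(\log n+\log\tfrac1{\varepsilon\delta}\,\log\log n\big)\Big)$$
bits. For polynomially small $\varepsilon$ and constant $\delta$, this is $\Omega(\varepsilon^{-2}\log\log n)$ words. iii) Even for constant $\varepsilon$, failure probability $1/n$ costs $\Omega(\log n\log\log n)$ bits.

## I. Introduction

The search for frequent items in a stream goes back at least to Misra and Gries [2]. Its $\ell_2$ version asks for all items whose frequency obeys $f_i\ge\varepsilon\|f\|_2$. CountSketch [3] finds them with $O(\varepsilon^{-2}\log^2n)$ bits, which is optimal if deletions are allowed [4]. For insertion-only streams this was improved by CountSieve [5] and then by BPTree [6], which uses $O(\varepsilon^{-2}\log\frac1{\varepsilon\delta}\log n)$ bits. On the other side, writing down the answer takes $\Omega(\varepsilon^{-2}\log n)$ bits. Kamath, Price and Woodruff [9] proved the bound $\Omega(\min\{\sqrt n/\varepsilon,\ \varepsilon^{-2}\log(1/\delta)\})$. To our knowledge, no bound above the size of the answer was known for any $\delta\ge1/\mathrm{poly}(n)$.

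Two recent works suggest that the size of the answer might be the truth. Braverman, Garg and Woodruff [7] attain it for randomly ordered streams. Velusamy and Yu [8] attain it when only the heavy items are randomly placed, given $\|f\|_2$ and free randomness. Both need $\log(1/\varepsilon)=O(\sqrt{\log n})$. The algorithm of [8] runs many trials in parallel, each with a fingerprint of $O(\log\log n)$ bits. Whether $O(\varepsilon^{-2}\log n)$ bits suffice for all streams and all $\varepsilon$ remained open.

We answer this question in the negative, by an argument that has a parallel in multiple access. Wunder, Flinth and Groß [1] split an OFDM band into random sub-channels, each of which receives only a few users. They call this the *sparsity capture effect*. The users keep a common support over many time-slots, and the receiver pools the evidence from these slots. We build a stream from similar common supports, at $\Theta(\log n)$ different durations, and show that *every* streaming algorithm is forced into sub-channeling. Its limited attention must then be shared between all durations. This costs $\log\log n$ bits for each user it follows.

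We take some terminology from [1], but none of its theorems. Several proof ideas come from elsewhere. Charging the memory for information of different ages is due to [7]. Braverman and Zamir [10] used a multi-scale argument of this kind for estimating $\|f\|_2$; see [11] for that problem at high probability. Controlling a repeated item through single occurrences in Hellinger distance goes back to [12], [13]. Letting the heavy item be absent half of the time is from [9]. Revealing a random number of inputs is the pinning technique of [14], [15]. The main new steps are Proposition 3 and Lemmas 9 and 10.

Section II sets up the model and Section III establishes sparsity capture. Section IV contains the lower bound and Section V its consequences. Technical proofs are in the appendix. Table I lists the notation.

| Symbol | Meaning |
|---|---|
| $S$ | Memory in bits |
| $k$ | Load, of order $\varepsilon^{-2}$ |
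| $T$, $m=kT$ | Number of time-slots, arrivals per slot |
| $L$, $x$ | $\log_2T$, and a power of two of order $L^{1/30}$ |
| $A_B$ | Common support of the block $B$ |
| $h$ | Test user |
| $M_t$, $O_t$ | State after slot $t$, observation in slot $t$ |
| $\Lambda=4S/k$ | Attention budget per user |

*Table I: Nomenclature*

## II. Model description

A stream is a sequence of at most $n$ elements of $[n]$, which we call *users*. User $i$ occurs $f_i$ times and is *heavy* if $f_i\ge\varepsilon\|f\|_2$.

An *$(\varepsilon,\delta)$-detector with $S$ bits* reads the stream once and has at most $2^S$ states. Its transitions and output may depend on the position and on a random string, neither of which is charged. From its final state it produces a list of at most $n/10$ users. For every stream, this list must contain all heavy users with probability at least $1-\delta$.

Outside Section V we assume that $n$ is larger than an absolute constant and that
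$$n^{-1/50}\le\varepsilon\le\tfrac1{80},\qquad \tfrac1n\le\delta\le\tfrac13,\qquad \varepsilon\delta\le(\log n)^{-10}.\tag{1}$$
Logarithms are natural unless marked. The signs $\lesssim$ and $\gtrsim$ hide absolute constants.

Put $k=\lfloor(80\varepsilon)^{-2}\rfloor$, and let $T$ be the power of two with $kT^2\le n<4kT^2$. Then $T\ge n^{0.48}/2$ and $k\le T^{0.1}$. Set $m=kT$ and $L=\log_2T$. Let $x$ be the largest power of two not exceeding $L^{1/30}$.

We may assume $S\ge k$, since the bound to be proved is much larger than $k$. Put $\Lambda=4S/k$, and $\Lambda_I=\Lambda|I|/T$ for $I\subseteq[T]$.

### A. Hierarchical supports

The stream consists of $T$ time-slots with $m$ arrivals each. Within a slot, arrivals are presented in sorted order. A dyadic subinterval of $[T]$ is called *left* if it is the left half of its parent. A *block* is a dyadic interval whose length lies in $[T^{0.6},T^{0.8}]$. There are three independent sources of arrivals.

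1) *Supports.* For a block $B$ put $\nu_B=m/(L|B|)$ and $\alpha_B=\nu_B/n$. Draw $A_B\subseteq[n]$ by including each user independently with probability $\alpha_B/(1+\alpha_B)$, conditioned on $|A_B|\le\lfloor m/(4L)\rfloor$. Each member of $A_B$ arrives once in every slot of $B$. Different blocks are independent. By the Chernoff bound, the unconditioned set reaches the cap with probability at most $n^{-3}$. Note that $1/n\le\alpha_B\le1/(T|B|)$.

2) *Pilots.* A *type* is a pair $(b,q)$, where $b$ is a block length and $q\le x/2$ is a power of two. There are $\Theta(L\log x)$ types, and at most $L^2$. The *frames* of the type are the left intervals $V$ of length $2qb$. The *comb* of a frame is the union of its $q$ left blocks of length $b$. A *pilot* of this type is a uniformly random user who tosses a fair coin for every frame. On heads it arrives once in every slot of the comb. We include $D$ independent pilots of each type, where $D=\lfloor\sqrt k\rfloor$ if $\varepsilon\le\delta$ and $D=0$ otherwise. By (1) there are at most $k$ pilots.

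3) *Fillers.* Slot $t$ has independent uniform users $z_{t,1},\dots,z_{t,m}$. An initial segment of them is used to bring the slot to exactly $m$ arrivals. At least $3m/4$ fillers are always used.

Let $\mathcal P$ denote the pilots with their coins, and let $\Omega$ consist of $\mathcal P$ and all supports.

### B. The test user

Let $h$ be an independent uniform user. Under the law $\mathbb P$ described so far, $h$ has no influence on the stream. For $G\subseteq[T]$, the law $\mathbb P^G$ is obtained by replacing the last used filler of every slot in $G$ by $h$. For a given type, $\mathbb P^*$ is the mixture of these laws in which $h$ acts as one more pilot of that type.

**Lemma 1.** *The random string of a detector can be fixed so that the following holds for every type. The event $\mathcal G$ that the $D$ pilots of this type are listed, while $h$ is not, satisfies*
$$\mathbb P(\mathcal G)\ge\tfrac12,\qquad\mathbb P^*(\mathcal G)\le(\varepsilon\delta)^{1/20}.$$

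*Proof.* We first bound $\|f\|_2$, under $\mathbb P$ or $\mathbb P^*$, treating the three sources separately.

- The number of equal pairs among the $mT$ filler variables has mean at most $mT/2$ and variance at most its mean.
- Without the caps, the counts $g_i=\sum_B|B|\mathbf 1\{i\in A_B\}$ are independent. Since $\sum_B\alpha_B|B|^2\le mT/n\le1$, we have $\mathbb Eg_i^2\le2mT/n$ and $\mathbb Eg_i^4\lesssim T^{1.6}$. The caps increase probabilities by at most a factor two.
- The at most $k+1$ pilots arrive at most $T/4$ times each. They are distinct except with probability $O(k^2/n)$.

By Chebyshev's inequality, with probability $1-O(T^{-0.4})$ the three parts have norms at most $2\sqrt kT$, $2\sqrt kT$ and $\sqrt kT$. Then $\varepsilon\|f\|_2\le T/16$. A pilot arrives $T/8$ times on average and tosses at least $T^{0.1}$ coins. So all pilots, including $h$ under $\mathbb P^*$, are heavy with probability $1-O(T^{-0.4})$.

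Suppose $\varepsilon\le\delta$. Fix a string for which all pilots are listed with $\mathbb P$-probability at least $0.6$. Under $\mathbb P$ the list is independent of $h$, so $\mathbb P(\mathcal G)\ge0.54$. Under $\mathbb P^*$ the $D+1$ pilots of the type are exchangeable. The events that a given one is the only one missing are disjoint. Hence $\mathbb P^*(\mathcal G)\le1/(D+1)\lesssim\varepsilon\le\sqrt{\varepsilon\delta}$.

Suppose $\delta<\varepsilon$, so that $D=0$ and $\delta\le(\log n)^{-5}$. Then $\mathbb P(\mathcal G)\ge0.9$ for every string. For some string, the sum of $\mathbb P^*(\mathcal G)$ over all types is at most $L^2(\delta+O(T^{-0.4}))\le\delta^{1/10}\le(\varepsilon\delta)^{1/20}$. ∎

From now on the detector is deterministic, and $M_t$ is its state after slot $t$.

### C. Proxy measurement model

Draw independent uniform numbers $u_t\in\{0,\dots,m/2-1\}$. The *observation* in slot $t$ is
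$$O_t=(u_t,\ z_{t,1},\dots,z_{t,u_t},\ M_t).$$
Define, under $\mathbb P$,
$$r_t(i)=n\,\mathbb P(z_{t,u_t+1}=i\mid\Omega,O_{\le t}),\quad \xi_t(i)=\big(\sqrt{r_t(i)}-1\big)^2,\quad e_t(i)=\mathbb E[\xi_t(i)\mid\Omega,O_{<t}].$$
The function $r_t$ is determined by $M_{t-1}$, $O_t$ and the non-filler arrivals of slot $t$. It satisfies $\mathbb E[r_t(i)\mid\Omega,O_{<t}]=1$. We call $w_t(i)=\xi_t(i)+e_t(i)$ the *attention* paid to $i$ in slot $t$. An omitted argument means $i=h$. We write $e(I)=\sum_{t\in I}e_t$, and likewise for other sequences.

Because slots are sorted, the used but unobserved fillers are exchangeable given $O_t$. By Bayes' rule, setting the last one to $i$ multiplies the probability of $O_t$ by $r_t(i)$. Thus the observations have the likelihood ratio
$$\frac{d\mathbb P^G}{d\mathbb P}=R_G:=\prod_{t\in G}r_t(h).\tag{2}$$
This also holds conditionally on $h$, $\Omega$ and all variables of the slots before $G$.

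Inserting $h$ throughout a block $B$ gives the same observations as adding it to $A_B$. Adding an element multiplies the probability of the support by $\alpha_B$. Hence
$$\mathbb E\sum_{i\in A_B}F(i,A_B\setminus\{i\})=\nu_B\,\mathbb E^B[\chi\,F(h,A_B)].\tag{3}$$
Here $\chi$ indicates that $h\notin A_B$ and that $|A_B|$ is below the cap, so $\mathbb P^B(\chi=0)\le2\alpha_B$. The function $F$ may also depend on the observations, the rest of $\Omega$, and the slots before $B$.

## III. Sparsity capture effect

In [1], sub-channels are sparse by design. Here the memory bound makes them sparse. Let $\Phi(r)=r\log r-r+1$, and recall that $\Phi(r)\ge(\sqrt r-1)^2$.

**Proposition 2.** *Let $J_t=-\log\mathbb P(M_t\mid\Omega,M_{t-1},u_t,z_{t,\le u_t})$, evaluated at the realized state. Then*
$$\frac1n\sum_i\Phi(r_t(i))\le\frac{4J_t}m.$$
*Consequently $\mathbb E\Phi(r_t)\le\Lambda/T$, even given $u_t$, and $\mathbb E\xi_t=\mathbb Ee_t\le\Lambda/T$.*

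*Proof.* At least $m/4$ used fillers are unobserved, and they are independent and uniform. Conditioning on $M_t$ gives them a joint law at relative entropy $J_t$ from the uniform one. This is at least the sum of the relative entropies of the marginals. Each marginal is $r_t(\cdot)/n$. Finally, $\mathbb EJ_t\le S$. ∎

So on average only an $O(\Lambda/T)$ fraction of the users receives attention of order one in a slot. These users form the sub-channel of that slot.

As defined, the sub-channel depends on the hidden supports. We need a version that can be read off the observations. Put
$$\bar r_t(i)=\mathbb E[r_t(i)\mid\mathcal P,O_{\le t}],\qquad\bar\xi_t(i)=\big(\sqrt{\bar r_t(i)}-1\big)^2,\qquad\bar w_t(i)=\bar\xi_t(i)+\mathbb E[\bar\xi_t(i)\mid\mathcal P,O_{<t}].$$

**Proposition 3.** *The function $\bar w_t(\cdot)$ is determined by $(\mathcal P,O_{\le t})$, and*
$$\sum_t\mathbb E\bar w_t\le2\Lambda,\qquad\sum_t\mathbb E(w_t-4\bar w_t)_+\lesssim\Lambda T^{-0.05}.$$

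The reason is that the supports have little entropy compared with the number of slots. The proof is in Appendix B.

## IV. Detection analysis – Main result

**Theorem 4.** *Under (1), every $(\varepsilon,\delta)$-detector with $S$ bits satisfies*
$$S\gtrsim\varepsilon^{-2}\,\log\frac1{\varepsilon\delta}\,\log\log n.$$

The detector may list a tenth of the universe. The bound therefore measures the cost of finding the heavy users, apart from any cost of naming them.

### A. A proof sketch

For each type, the detector must gather $\Omega(\log\frac1{\varepsilon\delta})$ units of evidence about a pilot. We split the evidence from one frame into two parts.

- The *linear part* is the sum of the effects of the individual blocks. A member of $A_B$ has the same effect on $B$ as a pilot. So this part forces the memory to hold information about the supports, separately for each of the $\log_2x$ frame lengths.
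- The *joint part* arises when a user is heard in one block and then retained, that is, likely to be heard again soon. A user who is not inserted receives a bounded amount of attention. At most block lengths, such a user is therefore heard twice only very rarely. The retained users thus form a very small subset of those heard, and steering a member of $A_B$ into this subset takes about $\log x$ bits.

Either way, a unit of evidence costs $\log x$, which is of order $\log\log n$.

### B. Sharing the memory between scales

For a left interval $V$ we introduce three random variables.

- $X_V$ consists of the fillers and numbers $u_t$ of its slots, and the supports of all blocks contained in $V$.
- $\mathcal E_V$ consists of $\mathcal P$, the fillers and numbers $u_t$ of earlier slots, and the supports of all blocks that end before $V$ or strictly contain $V$.
- $Z_V$ is the state at the end of the parent of $V$.

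The variables $X_V$ and $\mathcal E_V$ are independent. Put $\iota(V)=I(X_V;Z_V\mid\mathcal E_V)$.

**Lemma 5.** $\sum_{V\text{ left}}|V|\,\iota(V)\le ST=m\Lambda/4$.

*Proof.* Fix $t$. The left intervals $V_1,V_2,\dots$ whose right sibling contains $t$ partition the slots before $t$; list them from left to right. Let $\mathcal C$ be the supports of the blocks containing $t$. By the chain rule,
$$S\ge\sum_jI(X_{V_j};M_t\mid\mathcal E_{V_j},\mathcal C).$$
The state $Z_{V_j}$ is computed from $M_t$, $\mathcal C$, $\mathcal P$ and fresh randomness. So the $j$-th term is at least $I(X_{V_j};Z_{V_j}\mid\mathcal E_{V_j},\mathcal C)$. This is at least $\iota(V_j)$, because $\mathcal C$ is independent of $X_{V_j}$ given $\mathcal E_{V_j}$. Now sum over $t$. Each $V$ is counted $|V|$ times. ∎

We bound $\iota(V)$ from below by the Donsker–Varadhan inequality, in this form:
$$\mathbb E\big[e^{F(X_V,z,\mathcal E_V)}\mid\mathcal E_V\big]\le1\ \text{ for every fixed }z\quad\Longrightarrow\quad\iota(V)\ge\mathbb EF(X_V,Z_V,\mathcal E_V).\tag{4}$$

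### C. Auxiliary results

Fix a type and a frame $V$ with comb $G$. Let $K^0$ and $K^1$ be the laws of $Z_V$ given $(h,\mathcal E_V)$ under $\mathbb P$ and $\mathbb P^G$. Define
$$y_V=\frac{K^1-K^0}{K^1+K^0}(Z_V),\qquad\sigma_V=\mathbb E\sum_z\frac{(K^1(z)-K^0(z))^2}{K^1(z)+K^0(z)},$$
with $0/0=0$. We suppress the dependence on the type. The statistic $y_V=y_V(h)$ is determined by $(h,Z_V,\mathcal E_V)$, and
$$|y_V|\le1,\qquad\mathbb Ey_V^2\le\sigma_V,\qquad\sigma_V=\mathbb E[(R_G-1)y_V].$$

**Lemma 6.** *For every type, $\sum_V\sigma_V\gtrsim\log\frac1{\varepsilon\delta}$, where $V$ runs over its frames.*

*Proof.* Condition on $h$, $\mathcal P$ and the supports of all blocks longer than a frame. The parents of the frames tile $[T]$. The states $Z_V$ form a Markov chain, with transitions $K^0$ under $\mathbb P$ and $(K^0+K^1)/2$ under $\mathbb P^*$. Relative entropy is at most the $\chi^2$-divergence. By the chain rule, the relative entropy of the first chain from the second is therefore at most $\frac12\sum_V\sigma_V$ on average. By Lemma 1 and data processing, it is at least $\frac1{40}\log\frac1{\varepsilon\delta}-\log2$. ∎

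Let $B_1,\dots,B_q$ be the blocks of the comb in order. Write $R_p=R_{B_p}$ and $R_{>p}=\prod_{p'>p}R_{p'}$. Since $R_G-1=\sum_p(R_p-1)R_{>p}$, we have
$$\sigma_V=\underbrace{\sum_p\mathbb E[(R_p-1)y_V]}_{\Delta_V}+\underbrace{\sum_p\mathbb E[(R_p-1)(R_{>p}-1)y_V]}_{\Xi_V}.\tag{5}$$
These are the linear and the joint part. We start with the former.

**Lemma 7.** $\sum_{\text{types}}\sum_V(\Delta_V-\sigma_V/4)\lesssim L\Lambda$.

*Proof.* Fix a left interval $V$. For each type with $2qb=|V|$ and each block $B$ of its comb, put $\lambda=1/(4q)$ and
$$F_B=\lambda\sum_{i\in A_B}y_V(i)-\frac{\alpha_B}{1+\alpha_B}\sum_{i\in[n]}\big(\lambda y_V(i)+\lambda^2y_V(i)^2\big)-2n^{-3}.$$
Replace $Z_V$ by a fixed value. As $e^s\le1+s+s^2$ for $|s|\le1$, we get $\mathbb E[e^{F_B}\m\mathcal E_V]\le1$, the last term of $F_B$ paying for the cap. Different types use different block lengths, so all supports involved are independent. Thus (4) gives $\iota(V)\ge\sum_B\mathbb EF_B$. By (2) and (3),
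$$\mathbb EF_B\ge\nu_B\big(\lambda\,\mathbb E[(R_B-1)y_V]-\lambda^2\sigma_V-O(\alpha_B)\big).$$
Since $|V|\nu_B=2qm/L$, it follows that
$$|V|\,\iota(V)\ge\frac m{2L}\sum_{(b,q):\,2qb=|V|}\Big(\Delta_V-\frac{\sigma_V}4-O\Big(\frac{x^2}{Tb}\Big)\Big).$$
Sum over $V$ and apply Lemma 5. The error terms in the brackets add up to $O(1)$. ∎

The joint part needs two definitions. Let $B$ be a left block of length $b$.

- Let $\tau_B(i)$ be the first $t\in B$ with $\sum_{s\in B,\,s\le t}\bar w_s(i)\ge x^{-22}$, or $\infty$ if there is none. User $i$ is *heard* in $B$ if $\tau_B(i)<\infty$.
- Let $B^+$ be the set of slots that come after the parent of $B$ and lie in its dyadic ancestor of length $xb$. User $i$ is *retained* after $B$ if
$$Y_B(i):=\mathbb E\Big[\min\Big\{1,\sum_{t\in B^+}e_t(i)\Big\}\ \Big|\ Z_B,\mathcal E_B\Big]\ge x^{-3}.$$

Let $\mathcal F_B$ consist of $h$, $\mathcal P$, and the variables of all slots and blocks that begin by the end of the parent of $B$. Later slots depend on this past only through $Z_B$, $\mathcal P$ and the supports of the ancestors of $B$. Hence
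$$Y_B(h)=\mathbb E[\min\{1,e(B^+)\}\mid\mathcal F_B].\tag{6}$$
Let $\mathcal H_B$ be the event that $h$ is heard and retained. Summing over the left blocks of length $b$, define
$$a_b=\sum_B\mathbb P^B(\mathcal H_B),\qquad a_b^0=\sum_B\mathbb P(\mathcal H_B).$$

The next lemma says that the likelihood ratio rarely moves before the user is heard, and is rarely large at that moment. Write $R_{B,t}=\prod_{s\in B,\,s\le t}r_s$.

**Lemma 8.** *There are events $\mathcal D_B\subseteq\mathcal D_B'$ with the following properties.*

1. *Outside $\mathcal D_B$, if $|\sqrt{R_B}-1|>x^{-5}$ then $h$ is heard.*
2. *Outside $\mathcal D'_B$, if $h$ is heard then $R_{B,\tau_B}\le x/2$.*
3. *For every $b$, $\ \sum_{|B|=b}\big(\mathbb P(\mathcal D_B)+\mathbb P^B(\mathcal D'_B)\big)\lesssim\Lambda/\log x$.*

The proof is in Appendix C. We come to the two central estimates. The first sums over all $\Theta(L)$ block lengths, and yet has no factor $L$.

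**Lemma 9.** $\sum_ba_b^0\lesssim x^{26}\Lambda$.

*Proof.* Put $v_t=x^{22}\bar w_t+e_t$. By (6),
$$\mathbb P(\mathcal H_B)\le x^3\,\mathbb E\big[\min\{1,v(B)\}\min\{1,v(B^+)\}\big].$$
Given the sequence $v$, place an independent Poisson number of points, with mean $v_t$, in each slot $t$. A set $I$ is hit with probability at least $\frac12\min\{1,v(I)\}$. So the product above is at most four times the probability that both $B$ and $B^+$ are hit.

Let $N_b$ be the number of dyadic intervals of length $b$ that are hit. Inside an interval of length $xb$, the last hit block is not followed by another. Hence at most $N_b-N_{xb}$ left blocks of length $b$ have both $B$ and $B^+$ hit. The sum over $b$ telescopes to at most $\log_2x$ times the number of points. By Propositions 2 and 3, the expected number of points is $O(x^{22}\Lambda)$. ∎

**Lemma 10.** $\sum_ba_b\lesssim L\Lambda/\log x$.

*Proof.* Fix a left block $B$, and drop the index from $\alpha$, $\nu$ and $\tau$. Given $\mathcal E_B$, reveal the observations in $B$ one at a time. Whenever users become heard, go through them in increasing order and reveal whether they belong to $A_B$. This is possible because $\bar w_t$ is determined by $(\mathcal P,O_{\le t})$.

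Let $\pi_i$ be the conditional probability of $i\in A_B$ just before this fact is revealed. Call a heard user *ordinary* if $\pi_i\le x\alpha$, and *exceptional* otherwise. For a fixed set $\mathcal Y\subseteq[n]$ put
$$F=\sum_{i\in\mathcal Y\text{ ordinary}}\big(\mathbf 1\{i\in A_B\}\log x-x^2\alpha\big).$$
Each step multiplies $e^F$ by a factor with conditional mean at most $(1+x\pi_i)e^{-x^2\alpha}\le1$. So $\mathbb E[e^F\mid\mathcal E_B]\le1$. The set of retained users is determined by $(Z_B,\mathcal E_B)$, so we may use it as $\mathcal Y$ in (4). With (3), this gives
$$\iota(B)\ge\big(\nu\,\mathbb P^B(\mathcal H_B)-2\nu\alpha-N\big)\log x-x^2\nu\,\mathbb P(\mathcal H_B),\tag{7}$$
where $N$ is the expected number of exceptional members of $A_B$.

To bound $N$, let $N'$ be the expected number of all exceptional users. The definition of $\pi_i$ gives $N\ge x\alpha N'$. Whether $i$ is exceptional is determined by $\mathcal E_B$, $O_{\le\tau(i)}$ and $A_B\setminus\{i\}$. Apply (3), and then (2) at the stopping time $\tau$. Splitting according to whether $R_{B,\tau}\le x/2$ and using Lemma 8, we get
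$$N\le\nu\,\mathbb P^B(\mathcal D'_B)+\tfrac x2\alpha N'\le\nu\,\mathbb P^B(\mathcal D'_B)+\tfrac12N.$$
So $N\le2\nu\,\mathbb P^B(\mathcal D'_B)$.

Multiply (7) by $|B|$, note that $|B|\nu=m/L$, and sum over all left blocks. We have $\sum_B\alpha_B\le1/T$. Lemmas 5, 8 and 9 now yield
$$\log x\sum_ba_b\lesssim L\Lambda+x^{28}\Lambda\lesssim L\Lambda.\qquad∎$$

Finally, the joint part is carried by users who are heard and retained.

**Lemma 11.** *For every type $(b,q)$, $\ \sum_V|\Xi_V|\lesssim a_b+a_b^0+\Lambda/\log x$.*

This is also proved in Appendix C.

### D. Proof of the main result

*Proof of Theorem 4.* By (5), $\frac34\sigma_V=(\Delta_V-\sigma_V/4)+\Xi_V$. Sum over all types and frames. Each block length occurs in $\log_2x$ types. Lemmas 7 and 11, followed by Lemmas 9 and 10, give
$$\sum_{\text{types}}\sum_V\sigma_V\lesssim L\Lambda+\log x\sum_b\Big(a_b+a_b^0+\frac\Lambda{\log x}\Big)\lesssim L\Lambda.$$
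By Lemma 6, the left side is $\gtrsim L\log x\,\log\frac1{\varepsilon\delta}$. Hence $\Lambda\gtrsim\log x\,\log\frac1{\varepsilon\delta}$. Since $S=k\Lambda/4$, $k\gtrsim\varepsilon^{-2}$ and $\log x\gtrsim\log\log n$, the theorem follows. ∎

## V. Recovery analysis

The usual formulations ask for more than a detector. A *heavy hitters algorithm* reports every heavy user and no user with $f_i<\frac\varepsilon2\|f\|_2$. An *$\ell_\infty/\ell_2$ recovery algorithm* outputs $\hat f$ with $\|\hat f-f\|_\infty\le\frac\varepsilon4\|f\|_2$.

**Corollary 12.** *Let $n$ be large, $n^{-1/50}\le\varepsilon\le1/80$ and $1/n\le\delta\le1/3$. Every one-pass algorithm for either task on insertion-only streams of length at most $n$, with failure probability $\delta$, uses*
$$\Omega\Big(\varepsilon^{-2}\big(\log n+\log\tfrac1{\varepsilon\delta}\,\log\log n\big)\Big)$$
*bits.*

*Proof.* On a stream of $\lfloor\varepsilon^{-2}\rfloor$ distinct users, a correct output determines this set. Counting states gives $\Omega(\varepsilon^{-2}\log n)$. This proves the claim when $\varepsilon\delta>(\log n)^{-10}$.

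Otherwise Theorem 4 applies, because both tasks yield a detector. A correct list of heavy hitters has at most $4\varepsilon^{-2}\le n/10$ entries. For recovery, list the $\lfloor n/10\rfloor$ users with the largest estimates. A heavy user has $\hat f_i\ge\frac34\varepsilon\|f\|_2$, and at most $4\varepsilon^{-2}$ users can reach that value. ∎

Two cases deserve mention.

- For $\delta=1/3$ and $\varepsilon=n^{-1/50}$, one needs $\Omega(\varepsilon^{-2}\log\log n)$ words. So no algorithm uses $O(\varepsilon^{-2})$ words for all $\varepsilon$.
- For fixed $\varepsilon\le1/80$, an algorithm with $O(\log n)$ bits must fail with probability at least $\exp(-O(\log n/\log\log n))$. This is the exponent that [8] reaches by time-sharing for an evenly spread heavy item.

## VI. Conclusion

We showed that the $\ell_2$ heavy hitters of an arbitrarily ordered stream cannot in general be found within the memory needed to write them down. The proof establishes sparsity capture as a constraint on every algorithm. Joint detection across time-slots then costs $\log\log n$ bits for each of the $\varepsilon^{-2}\log\frac1{\varepsilon\delta}$ units of evidence required.

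We do not prove a matching upper bound, so a gap to BPTree remains. Our argument is limited to one pass and to $\varepsilon\ge n^{-1/50}$, and the constants have not been optimized.

## Appendix

### A. Two martingale inequalities

Fix $G\subseteq[T]$ and condition on $h$ and $\Omega$. Both lemmas remain valid if we also condition on any slots before $G$. Sums and products below run over $s\in G$.

Put $\rho_t=\prod_{s\le t}\sqrt{r_s}$. The conditional mean of $\sqrt{r_s}$ is $1-e_s/2$. Therefore
$$\rho_t-1=U_t-\frac12\sum_{s\le t}\rho_{s-1}e_s,\qquad U_t=\sum_{s\le t}\rho_{s-1}\Big(\sqrt{r_s}-1+\frac{e_s}2\Big),\tag{8}$$
and $U$ is a martingale. While $\rho_{s-1}\le2$, its increments have conditional variance at most $4e_s$ and modulus at most $2\sqrt{\xi_s}+e_s$.

The first lemma is a localized form of the subadditivity of the Hellinger distance; compare [13].

**Lemma 13.** $\mathbb E(\sqrt{R_G}-1)^2\lesssim\mathbb E\min\{1,e(G)\}$.

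*Proof.* Stop when $|\rho_t-1|>1/2$, when the next step would take $\sum e_s$ above $1$, or at the end of $G$. This is a stopping time $\theta$, because $e$ is predictable. By (8), $\mathbb E(\rho_\theta-1)^2\lesssim\mathbb E\min\{1,e(G)\}$.

If we stop early, the conditional mean of $(\sqrt{R_G}-1)^2$ is at most $\rho_\theta^2+1$. In that case $|\rho_\theta-1|>1/2$ or $e(G)>1$, so $\rho_\theta^2+1\le14(\rho_\theta-1)^2+3\cdot\mathbf 1\{e(G)>1\}$. ∎

**Lemma 14.** *Let $0<\eta\le1/2$ and $0<\beta\le(\eta/20)^2$. Let $\theta$ be the first time with $|\rho_\theta-1|>\eta$. Then*
$$\mathbb P\Big(\theta<\infty,\ \sum_{s\le\theta}w_s\le\beta\Big)\lesssim\beta\eta^{-4}\,\mathbb Ee(G).$$

*Proof.* Stop $U$ at $\theta$. On the event in question, $|U_\theta|\ge3\eta/4$ and all increments have modulus at most $\eta/4$. So $|U|$ first reaches $\eta/4$ at a value of at most $\eta/2$, and then moves by at least another $\eta/4$.

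By Doob's inequality, the first step has probability $O(\eta^{-2}\mathbb Ee(G))$. For the second step, stop also before $\sum e_s$ exceeds $\beta$. Its conditional probability is then $O(\beta\eta^{-2})$. ∎

### B. The observable sub-channel

*Proof of Proposition 3.* The function $(\sqrt r-1)^2$ is convex, so $\mathbb E\bar\xi_t\le\mathbb E\xi_t$. This gives the first bound.

Put $I_t=I(\Omega;O_t\mid\mathcal P,O_{<t})$. Each user lies in $A_B$ with probability at most $\alpha_B$. By subadditivity of entropy,
$$\sum_tI_t\le H(\Omega\mid\mathcal P)\lesssim\log n\sum_B\nu_B\lesssim mT^{-0.2}.\tag{9}$$

*Step 1: $r_t$ is close to $\bar r_t$.* Let $\gamma_t=(\sqrt{r_t}-\sqrt{\bar r_t})^2$ and
$$d_{t,v}=I(\Omega;z_{t,v+1}\mid\mathcal P,O_{<t},M_t,z_{t,\le v}).$$
This is the mean relative entropy of $r_t(\cdot)/n$ from $\bar r_t(\cdot)/n$, given $u_t=v$. Hence $\mathbb E\gamma_t\le\frac2m\sum_{v<m/2}d_{t,v}$.

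We have two bounds on these terms. First, $d_{t,v}$ is at most the mean relative entropy of $r_t(\cdot)/n$ from the uniform law, so $d_{t,v}\le\Lambda/T$ by Proposition 2. Second, the chain rule gives $\sum_v\mathbb P(u_t>v)\,d_{t,v}\le I_t$. Use the second bound for those $v$ with $\mathbb P(u_t>v)\ge T^{-0.1}$. Use the first for the remaining $O(T^{-0.1})$ fraction. By (9),
$$\sum_t\mathbb E\gamma_t\lesssim T^{0.1}T^{-0.2}+\Lambda T^{-0.1}\lesssim\Lambda T^{-0.1}.\tag{10}$$

*Step 2: the conditional means.* Let $\ell_t=\mathbb P(O_t\mid\Omega,O_{<t})/\mathbb P(O_t\mid\mathcal P,O_{<t})$, evaluated at the realized observation. For every $i$,
$$\mathbb E[\bar\xi_t(i)\mathbf 1\{\ell_t\le2\}\mid\Omega,O_{<t}]\le2\,\mathbb E[\bar\xi_t(i)\mid\mathcal P,O_{<t}].$$
Together with $\xi_t\le2\bar\xi_t+2\gamma_t$ and $\bar\xi_t\le2\xi_t+2\gamma_t$, this gives
$$\mathbb E(w_t-4\bar w_t)_+\le8\,\mathbb E\gamma_t+4\,\mathbb E[\xi_t\mathbf 1\{\ell_t>2\}].\tag{11}$$
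Since $\Phi(\ell)\gtrsim\ell$ for $\ell>2$, we have $\mathbb P(\ell_t>2)\lesssim I_t$. There are at most $2^S$ states, so $\mathbb P(J_t>S+s)\le e^{-s}$ and $\mathbb EJ_t^2\lesssim S^2$. Now use the pointwise bound of Proposition 2, Cauchy–Schwarz and (9):
$$\sum_t\mathbb E[\xi_t\mathbf 1\{\ell_t>2\}]\lesssim\frac Sm\sum_t\sqrt{I_t}\lesssim\frac\Lambda T\sqrt{T\cdot kT^{0.8}}\le\Lambda T^{-0.05}.$$
The last step uses $k\le T^{0.1}$. Insert this and (10) into (11). ∎

### C. The deviation lemmata

*Proof of Lemma 8.* Let $\theta$ be the first $t\in B$ with $|\sqrt{R_{B,t}}-1|>x^{-5}$, or $\infty$ if there is none. Define
$$\mathcal D_B=\{\theta<\tau_B\},\qquad\mathcal J_B=\{r_t>x/8\text{ for some }t\in B\text{ with }t\le\theta\},\qquad\mathcal D'_B=\mathcal D_B\cup\mathcal J_B.$$
Property 1 is immediate. Property 2 holds because $R_{B,t-1}\le4$ for $t\le\theta$.

On $\mathcal D_B$, the sum of $\bar w_t$ over $B$ up to $\theta$ is below $x^{-22}$. So either the corresponding sum of $w_t$ is at most $5x^{-22}$, or $\sum_{t\in B}(w_t-4\bar w_t)_+\ge x^{-22}$. Lemma 14 bounds the probability of the first case by $O(\Lambda_B/x^2)$. For the second we use Markov's inequality and Proposition 3. Thus
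$$\sum_{|B|=b}\mathbb P(\mathcal D_B)\lesssim\Lambda x^{-2}+x^{22}\Lambda T^{-0.05}\lesssim\Lambda x^{-2}.$$
The event $\mathcal D_B\setminus\mathcal J_B$ is determined at time $\theta$, and $R_{B,\theta}\le x/2$ on it. So $\mathbb P^B(\mathcal D_B\setminus\mathcal J_B)\le x\,\mathbb P(\mathcal D_B)$. Finally, $\Phi(r)\ge r(\log r-1)$ and Proposition 2 give
$$\mathbb P^B(\mathcal J_B)\le4\sum_{t\in B}\mathbb E[r_t\mathbf 1\{r_t>x/8\}]\lesssim\Lambda_B/\log x.$$
Summing over $B$ proves property 3. ∎

*Proof of Lemma 11.* Fix a frame $V$ with comb $G$. By data processing for the Hellinger distance and Lemma 13,
$$\sigma_V\le2\,\mathbb E(\sqrt{R_G}-1)^2\lesssim\Lambda_V.$$
Hence, for every $G'\subseteq G$,
$$\mathbb E[R_{G'}y_V^2]\le2\,\mathbb Ey_V^2+2\,\mathbb E(\sqrt{R_{G'}}-1)^2\lesssim\Lambda_V.\tag{12}$$
Consider the term of $\Xi_V$ that belongs to $B=B_p$. We split it according to whether $h$ is retained after $B$. This event and $R_p$ are both determined by $\mathcal F_B$.

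*Not retained.* The later blocks of the comb lie in $B^+$. By Lemma 13 and (6),
$$\mathbb E[(\sqrt{R_{>p}}-1)^2\mid\mathcal F_B]\lesssim Y_B(h)<x^{-3}.$$
Write $R-1=(\sqrt R-1)(\sqrt R+1)$ for both ratios and apply Cauchy–Schwarz. By Lemma 13 and (12), this part is at most a constant times
$$\Big(x^{-3}\,\mathbb E(\sqrt{R_p}-1)^2\Big)^{1/2}\Big(\mathbb E[(R_p+1)(R_{>p}+1)y_V^2]\Big)^{1/2}\lesssim\sqrt{x^{-3}\Lambda_B\Lambda_V}\le\frac{\Lambda_B}x.$$

*Retained.* Since $\mathbb E[|R_{>p}-1|\mid\mathcal F_B]\le2$, this part is at most $2\,\mathbb E[|R_p-1|\mathbf 1\{h\text{ retained}\}]$. By Markov's inequality, $h$ is retained with probability at most $x^3\,\mathbb Ee(B^+)\le x^4\Lambda_B$. So the outcomes with $|\sqrt{R_p}-1|\le x^{-5}$ contribute $O(\Lambda_B/x)$. On the others, use $|R_p-1|\le R_p+1$ and property 1 of Lemma 8. They contribute at most
$$2\big(\mathbb P^B(\mathcal H_B)+\mathbb P(\mathcal H_B)+\mathbb P^B(\mathcal D_B)+\mathbb P(\mathcal D_B)\big).$$

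Each left block of length $b$ lies in at most one frame of the type. Summing over these blocks and using property 3 of Lemma 8 completes the proof. ∎
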